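# Almost every matroid has girth at least its rank minus one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crapo and Rota suggested in 1970 that paving matroids predominate, that is, that a typical matroid of rank $r$ has no circuit with fewer than $r$ elements. We prove this with $r-1$ in place of $r$, and show that the truncation of almost every matroid is sparse paving. A typical matroid on $n$ elements has rank about $n/2$, and the best previous lower bound on its girth was of order $\log n$. We also prove the conjecture of Mayhew, Newman, Welsh and Whittle that almost all matroids, labelled or unlabelled, are asymmetric.

## 1. Introduction

Let $m_n$ be the number of matroids on $E=\{1,\dots,n\}$, and let $f_n$ be the number of their isomorphism classes. The *girth* of a matroid is the size of a smallest circuit, and the *cogirth* is the girth of the dual. A matroid of rank $r$ is *paving* if its girth is at least $r$. It is *sparse paving* if its dual is also paving. Let $s_n$ count the sparse paving matroids on $E$. We put $N=\binom n{\lfloor n/2\rfloor}$ and take logarithms to base 2.

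Welsh's inequality $f_{n+m}\ge f_nf_m$ was proved by Crapo and Schmitt [6] and by Lemos [9]. It belongs to the larger problem of counting matroids and describing a typical one. Two central conjectures in this area are the following.

**Paving conjecture** (Crapo and Rota [5]; Mayhew, Newman, Welsh and Whittle [11]). *Almost all matroids are paving.*

**Asymmetry conjecture** [11]. *Almost all matroids have trivial automorphism group.*

### Previous results

Knuth [8] and Graham and Sloane [7] for the lower bound, and Bansal, Pendavingh and van der Pol [2] for the upper bound, showed that
$$N/n\le \log s_n\le\log m_n\le(2+o(1))N/n .$$
Lowrance, Oxley, Semple and Welsh [10] proved that almost all matroids are 3-connected. The strongest results towards the two conjectures are due to Pendavingh and van der Pol.

- We have $\log m_n\sim\log s_n$, and almost all matroids have rank $n/2+O(\sqrt n)$ [12].
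- Almost all matroids have girth $\Omega(\log n)$ and Tutte connectivity $\Omega(\sqrt{\log n})$. The proportion of $r$-sets that are dependent lies between $\Omega(1/n)$ and $O(\log^3n/n)$ [13]. Girth linear in $n$ appears there only as a consequence of a further conjecture.
- The automorphism group of almost every matroid is trivial or generated by one transposition [14].

Recent work treats small rank [3] and lower bounds on the number of paving matroids that are not sparse paving [1].

### New results

**Theorem 1.** *There is a constant $c>0$ such that, for large $n$, a uniformly random matroid on $E$ has the following properties with probability at least $1-n^{-cn}$. Here $r$ denotes its rank.*

1. *Every set of at most $r-2$ elements is independent.*
2. *Every set of at least $r+2$ elements is spanning.*
3. *Every set of $r$ elements has rank at least $r-1$.*

*In particular, its girth is at least $r-1$ and its truncation is sparse paving.*

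**Theorem 2.** *The asymmetry conjecture holds for both labelled and unlabelled matroids, and $f_n\sim m_n/n!$. Every isomorphism-invariant property of almost all labelled matroids holds for almost all unlabelled matroids.*

**Corollary 3.** *Almost all matroids have Tutte connectivity at least $\min(r,n-r)-2=n/2-O(\sqrt n)$. In almost all matroids, the proportion of $r$-sets that are dependent is at most $(4+o(1))/n$, and hence is $\Theta(1/n)$.*

We do not prove the paving conjecture itself, because circuits with exactly $r-1$ elements remain possible. Section 7 gives an example showing that the operation we use cannot exclude them.

### Method

The proof is in the spirit of Peierls's contour argument. The dependent $r$-sets form clusters in the Johnson graph, and any cluster may be replaced by a stable subset of itself. We show that a large cluster has many replacements from which it can be reconstructed cheaply. Large clusters are therefore rare. Starting from logarithmic girth, one application of this estimate gives linear girth, and a second gives Theorem 1.

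Throughout, $n$ is sufficiently large and probabilities refer to the uniform distribution on the matroids on $E$. We use the bound $\binom q{\le p}\le(eq/p)^p$.

## 2. Clusters and cliques

Fix $0<r<n$. The *Johnson graph* $J$ has the $r$-subsets of $E$ as vertices, two being adjacent if they share $r-1$ elements. Colouring each vertex by the sum of its elements modulo $n$ is a proper colouring [7]. Hence
$$\text{every vertex set $K$ contains a stable set of size at least $|K|/n$.}\tag{1}$$

For $X\subseteq E$, the *cone* $\langle X\rangle$ consists of the vertices that contain $X$ or are contained in $X$. Its *height* is $\bigl||X|-r\bigr|$. Cones induce connected subgraphs. We reserve the word *clique* for cones of height one. Each vertex lies in $n$ cliques. Each edge $YY'$ lies in two, namely $\langle Y\cap Y'\rangle$ and $\langle Y\cup Y'\rangle$.

Let $M$ be a matroid of rank $r$. A *non-basis* is a dependent $r$-set, and a clique is *full* if all its vertices are non-bases. A *cluster* is the vertex set of a component of the subgraph induced by the non-bases.

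The one-vertex clusters are the circuit-hyperplanes. We write $W(M)$ for the set of circuit-hyperplanes and $U(M)$ for the set of all other non-bases. The matroid is sparse paving exactly when $U(M)=\emptyset$, and sparse paving matroids of rank $r$ correspond bijectively to stable sets of $J$.

A vertex $Y$ of rank $r-1$ contains a unique circuit $C(Y)$ and spans a hyperplane $H(Y)$. Put
$$a(Y)=r-|C(Y)|,\qquad b(Y)=|H(Y)|-r .$$
Passing to complements and to the dual matroid interchanges $a$ and $b$. A non-basis $Y$ is *shallow* if it has rank $r-1$ and $a(Y),b(Y)\le2$. Otherwise it is *deep*.

**Lemma 4.**

(a) *Two adjacent non-bases lie in a common full clique.*

(b) *If the girth and cogirth are at least $g$, every clique that is not full contains at least $g$ bases.*

(c) *A vertex $Y$ of rank $r-1$ lies in exactly $a(Y)+b(Y)$ full cliques. If $Y$ is shallow, this number is at most four, and every other clique through $Y$ contains at most three non-bases.*

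*Proof.* (a) Let $Y,Y'$ be the non-bases. If $Y\cap Y'$ is dependent, its clique is full. Otherwise it spans both $Y$ and $Y'$, so $\langle Y\cup Y'\rangle$ is full.

(b) By duality, consider $\langle X\rangle$ with $X$ independent and $|X|=r-1$. The elements $f$ for which $X+f$ is a basis form a cocircuit.

(c) The clique $\langle Y-e\rangle$ is full exactly when $e\notin C(Y)$. If $e\in C(Y)$, its non-bases are the $b(Y)+1$ sets $Y-e+f$ with $f\in H(Y)\setminus(Y-e)$. The cliques $\langle Y+f\rangle$ are treated dually. ∎

The following operations are described in [13]. We include a proof.

**Lemma 5.**

(a) *Declaring all vertices of a cluster $K$ to be bases gives a matroid.*

(b) *If $Y$ and all its neighbours are bases, declaring $Y$ a non-basis gives a matroid.*

*Hence, for every stable $S\subseteq K$, declaring the vertices of $K\setminus S$ to be bases gives a matroid $M_S$.*

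*Proof.* Let $B,B'$ belong to the new family, and let $e\in B\setminus B'$.

(a) Suppose that no $B-e+f$ with $f\in B'\setminus B$ is in the new family. These sets are non-bases outside $K$ and are adjacent to $B$. So $B\notin K$, and $B$ is a basis of $M$. The hyperplane $H$ spanned by $B-e$ contains every such $f$, and hence contains $B'$. Thus $B'\in K$. But $\langle H\rangle$ is a connected set of non-bases containing both $B'$ and $B-e+f$, a contradiction.

(b) Some $B-e+f$ with $f\in B'\setminus B$ is a basis of $M$. If it equals $Y$, then $B'\ne Y$ gives another element $f'\in B'\setminus B$. The set $B-e+f'$ is a neighbour of $Y$, and so is in the new family. ∎

## 3. The starting estimate

We need the logarithmic girth bound of [13] with a small exceptional probability. We derive it from their encoding lemma, largely following their argument.

**Theorem A** ([13, Lemmas 2.11 and 3.3]). *Let $\zeta=57N\log^2n/n^2$. For large $n$ and $0<r<n$, there is a set $\Sigma$ of size at most $2^\zeta$ with the following property. Each rank-$r$ matroid $M$ on $E$ without loops or coloops can be assigned an element $\sigma\in\Sigma$, an integer $\tau\ge0$, a vertex set $W_0$, and at least $2^\tau$ sets $T$ of $\tau$ vertices, such that for each $T$:*

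- *$T$ is disjoint from $W_0$, and $T\cup W_0$ is stable;*
- *$(\sigma,T\cup W_0)$ determines $M$;*
- *$(\sigma,T)$ determines $U(M)$.*

**Lemma 6.** *There is a class $\mathcal G$ containing all but at most $2^{-n^2}m_n$ matroids on $E$ such that:*

(i) *every member has rank $r$ with $\binom nr\ge2^n/n$, so $r=(\frac12+o(1))n$;*

(ii) *every member has girth and cogirth at least $\frac12\log n$;*

(iii) *the pair $(r,U(M))$ takes $2^{o(N/n)}$ values on $\mathcal G$.*

*Proof.* Start with the matroids having no loop or coloop, and discard three classes.

First discard those with $\tau>2\zeta$. There are at most $2^\zeta s_n$ pairs $(M,T)$, so this discards at most $2^{-\zeta}s_n$ matroids. On the rest, the number of values of $(r,U(M))$ is at most
$$L=n2^\zeta\binom N{\le2\zeta}=2^{O(N\log^3n/n^2)}.$$

Next discard those with $|W(M)|<N/(n\log^2n)$. They number at most $L\,2^{O(N/(n\log n))}\le2^{-N/(2n)}s_n$.

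Finally discard those with $|U(M)|>N\log^4n/n$. Given $(r,U)$, use (1) to fix a stable $S\subseteq U$ with $|S|\ge|U|/n$. If $U(M)=U$ and $S'\subseteq S$, then $W(M)\cup S'$ is stable and determines both $M$ and $S'$. So this step discards at most $L\,2^{-N\log^4n/n^2}s_n$ matroids.

Let $\mathcal G$ be the remaining class. It satisfies (iii). The cliques of one of the two kinds have more than $n/2$ vertices and cover $J$ evenly, so a stable set has at most $\frac2n\binom nr$ vertices. Applied to $W(M)$, this gives $\binom nr\ge N/(2\log^2n)$, which proves (i).

It follows that $|U(M)|\le n^{-1+o(1)}\binom nr$. A circuit with fewer than $\frac12\log n$ elements would be contained in at least $n^{-1/2-o(1)}\binom nr$ vertices, all in $U(M)$. Together with the dual argument, this proves (ii).

It remains to count matroids with a loop or coloop. They number at most $2n\,m_{n-1}$, and they form a proportion $o(1)$ by [11, Theorem 2.3]. Applying the above to $n-1$ therefore shows that at least $m_{n-1}/2$ matroids on $n-1$ elements have at least $2^n/n^2$ circuit-hyperplanes.

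In each of these, greedily choose at least $2^n/n^6$ circuit-hyperplanes that pairwise share at most $r-3$ elements. No two meet in rank $r-2$, so every subfamily is a linear subclass of hyperplanes. By Crapo's theorem [4], distinct linear subclasses give distinct single-element extensions. Hence $m_n\ge\frac12m_{n-1}2^{2^n/n^6}$, which gives the required bound. ∎

## 4. The switching inequality

In this section $0.49n\le r\le0.51n$, and $g$ is an integer with $\frac12\log n\le g\le n/3$. Call a matroid *admissible* if it has rank $r$ and its girth and cogirth are at least $g$.

We first show that the deep vertices of a cluster have a short description.

**Lemma 7.** *There is an absolute constant $C_0\ge1$ with the following property. Let $K$ be a cluster with $k$ vertices in an admissible matroid. Then the deep vertices of $K$ are covered by a family $\mathcal D$ of cones contained in $K$, with*
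$$\sum_{Z\in\mathcal D}\bigl(1+\operatorname{height}(Z)\bigr)\le w:=\left\lceil C_0\Bigl(\frac k{ng^2}+\frac k{n^2}\Bigr)\right\rceil .\tag{2}$$
*If every vertex of $K$ of rank $r-1$ is shallow, then $K$ has at most $C_0k/n^2$ deep vertices.*

*Proof.* **Vertices of rank $r-1$.** For each deep $Y\in K$ of rank $r-1$, put $\langle C(Y)\rangle$ in $\mathcal D$ if $a(Y)\ge b(Y)$, and put $\langle H(Y)\rangle$ in $\mathcal D$ otherwise. These cones lie in $K$.

Consider a chosen circuit $C=C(Y)$, so that $a=a(Y)\ge3$. Its closure lies in $H(Y)$ and avoids $Y\setminus C$. It therefore has at most $r+b(Y)-a\le r$ elements.

Extend $C$ by $a$ elements, one at a time, increasing the rank at each step. There are at least $n-r$ choices for the first element. For $j\ge1$, a flat of rank $r-j$ misses at least $g+j-1$ elements. So the number of resulting $r$-sets is at least
$$(n-r)\prod_{j=2}^a\frac{g+j-1}{j}\ \ge\ (n-r)\,\frac{g^2}6\prod_{j=4}^a\frac{j+1}j\ =\ \frac{(n-r)g^2(a+1)}{24}.$$
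Each of these sets lies in $K$ and has $C$ as its unique circuit. Different circuits thus give disjoint families of vertices. The chosen circuits therefore contribute $O(k/(ng^2))$ to the sum in (2). The hyperplanes are treated dually.

**Vertices of smaller rank.** Let $Y\in K$ have rank $r-j$, where $j\ge2$. A *companion* of $Y$ is obtained by deleting $j-1$ elements without lowering the rank, and then adding $j-1$ elements, each of which raises the rank. A companion $Y'$ has rank $r-1$ and satisfies
$$C(Y')\subseteq Y\subseteq H(Y'),\qquad a(Y')\ge j-1.\tag{3}$$
In particular $Y'\in K$. If some companion is deep, its chosen cone already covers $Y$.

Call $Y$ *exceptional* if all its companions are shallow. In that case $j\le3$. Fix one companion $Y'$, and take any $e\in C(Y')$ and $f\notin H(Y')$. Since $e$ lies in a circuit of $Y$ and $f$ is outside the closure of $Y$, some companion deletes $e$ and adds $f$. Each companion accounts for at most four pairs $(e,f)$. So $Y$ has at least $(r-2)(n-r-2)/4$ companions.

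By (3), a shallow vertex is a companion of at most $2^4$ sets. Hence there are $O(k/n^2)$ exceptional vertices. Add each of them to $\mathcal D$ as a cone of height zero. This proves (2). Under the last hypothesis of the lemma, every deep vertex is exceptional. ∎

The next proposition is the main step.

**Proposition 8.** *Fix a vertex $Y_0$, an integer $k\ge1$ and a real number $h\ge0$. Let $\mathcal M$ be a class of admissible matroids. Suppose that in each of them $Y_0$ lies in a cluster with exactly $k$ vertices and at least $2^h$ stable subsets. Then, with $w$ as in (2),*
$$|\mathcal M|\le k\,n^{9w}\,2^{-h\log g/(48\log n)}\,m_n .$$

*Proof.* For each $M\in\mathcal M$, let $K$ be the cluster of $Y_0$. Fix a family $\mathcal D$ as in Lemma 7, and let $D$ be its union. All vertices of $K\setminus D$ are shallow.

**Step 1: exploring the cluster.** Call $A\subseteq K$ *closed* if it contains:

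- (C1) every cone of $\mathcal D$ that meets $A$;
- (C2) every clique with fewer than $g$ vertices outside $A$;
- (C3) every clique with at least four vertices in $A\setminus D$.

For any $A\subseteq K$, a clique as in (C2) or (C3) meets $K$ and is full, by Lemma 4(b) or (c). So $K$ is closed. Intersections of closed sets are closed. Each $A\subseteq K$ therefore has a least closed superset $\overline A$, obtained by applying the three rules repeatedly in any order.

A clique *crosses* $A$ if it is full, meets $A$, and is not contained in $A$. By Lemma 4(a), some clique crosses every nonempty proper subset of $K$.

Put $A_0=\overline{\{Y_0\}}$. While $A_{i-1}\ne K$, let $Q_i$ be the crossing clique with the **largest** number of vertices in $A_{i-1}$, breaking ties by a fixed order on all cliques. Then put $A_i=\overline{A_{i-1}\cup Q_i}$.

Call step $i$ *special* if $Q_i\setminus A_{i-1}$ meets $D$, and *ordinary* otherwise. Each special step absorbs a new member of $\mathcal D$, so there are at most $w$ special steps. Let $\mathcal M_t$ consist of the members of $\mathcal M$ with exactly $t$ ordinary steps, where $0\le t<k$. We bound $|\mathcal M_t|$ in two ways.

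**Step 2: a decoder.** We describe a deterministic procedure that repeats the exploration, starting from $Y_0$, by asking yes/no questions about $M$. At most $u$ of the cliques $Q_i$ are designated as *announced*. Put $p=w+2u$.

Whenever the decoder adds a vertex $Y$ to its current set, it asks whether $Y$ lies in a member of $\mathcal D$ not yet identified. If so, it identifies the first such cone $\langle X\rangle$ by asking, for each $e\in E$, whether $e\in X\triangle Y$. It repeats this until no such cone remains. It then does the same for the announced cliques through $Y$.

Identifying a cone $Z$ takes $n+1$ questions, of which $1+\operatorname{height}(Z)$ are answered yes. So there are at most $p$ affirmative answers in all. Since $p\ge w\ge k/n^2$, the number of questions is at most
$$2k+(n+1)p\le3n^2p.$$
After padding with negative answers, the number of possible answer strings is at most
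$$(3en^2)^p\le n^{3p}.\tag{4}$$

The decoder always knows the members of $\mathcal D$ that meet its current set, so it can compute closures. At $A_{i-1}$ it forms a list of crossing cliques, which includes all announced cliques that cross $A_{i-1}$. It selects from this list by the rule of Step 1, and stops if the list is empty. Provided that $Q_i$ is on the list at every step, it reproduces the exploration and outputs $K$.

**Step 3: few ordinary steps.** Announce every $Q_i$, taking $u=w+t$. By (4), there are at most $n^{9w+6t}$ possibilities for $K$.

For each stable $S\subseteq K$, form the matroid $M_S$ of Lemma 5. The pair $(M_S,K)$ determines $(M,S)$. Hence
$$|\mathcal M_t|\le n^{9w+6t}\,2^{-h}\,m_n.\tag{5}$$

**Step 4: marking the cliques.** When $t$ is large, we use $S$ itself to record most of the exploration. Assume $t\ge1$.

For each ordinary step $i$, rule (C2) allows us to fix a set $P_i\subseteq Q_i\setminus A_{i-1}$ of size $g$. The sets $P_i$ are pairwise disjoint and avoid $D$.

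A vertex $s\in P_i$ has at most 12 neighbours in $\bigcup_{j<i}P_j$. Indeed, these neighbours belong to $A_{i-1}\setminus D$ and lie in the at most four full cliques through $s$. None of those cliques is contained in $A_{i-1}$. By (C3), each has at most three vertices in $A_{i-1}\setminus D$.

Choose *markers* $s_i\in P_i$ independently and uniformly. Call $i$ *bad* if $s_i$ is adjacent to some $s_j$ with $j<i$. This has probability at most $12/g$. By Markov's inequality, at least half of the $g^t$ choices have at most $24t/g$ bad indices.

For each such choice, let $S$ consist of the markers whose indices are not bad. Then $S$ is stable, and it determines all markers except the bad ones. The number of distinct sets $S$ obtained is therefore at least
$$\tfrac12\,g^{\,t-24t/g}\ge g^{t/2}.\tag{6}$$

**Step 5: reading the markers.** Take one of these sets $S$, and give $M_S$ to the decoder. Announce only the cliques of special and bad steps, taking $u=w+\lfloor24t/g\rfloor$.

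At $A=A_{i-1}$, the decoder also examines every non-basis $s$ of $M_S$ that lies outside $A$ and has a neighbour in $A$. Such a vertex is a non-basis of $M$ with a neighbour in $K$. It therefore belongs to $S$, and is shallow in $M$. There are two cases.

1. *Some clique through $s$ has at least three vertices in $A$.* Every such clique is full in $M$, by Lemma 4(c). The decoder adds them all to its list, without asking anything.

2. *Every clique through $s$ has at most two vertices in $A$.* By Lemma 4(a) and (c), $s$ has at most eight neighbours in $A$. So at most 16 cliques through $s$ meet $A$. The decoder asks which of these are full in $M$, never repeating a question, and lists the full ones.

Every listed clique crosses $A$. We check that $Q_i$ is listed. This is clear if it is announced. Otherwise $s_i\in S$, and the decoder examines $s_i$. In case 2 it finds $Q_i$ by asking. In case 1, some crossing clique has at least three vertices in $A$. The maximality in the choice of $Q_i$ then gives $|Q_i\cap A|\ge3$, so $Q_i$ is listed. Thus the decoder recovers $K$.

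For a fixed marker $s$, the family of cliques through $s$ that meet $A$ only grows as $A$ grows. It has at most 16 members on the last occasion when $s$ is in case 2. So the whole run involves at most $16t$ additional questions, whose answers we record in a second string.

By (4) and $g\ge\frac12\log n$, each matroid arises as $M_S$ from at most
$$n^{9w+144t/g}\,2^{16t}\le n^{9w}\,2^{304t}$$
of the pairs $(M,S)$. Combining this with (6), and using $g\to\infty$, we obtain
$$|\mathcal M_t|\le n^{9w}\,2^{304t}\,g^{-t/2}\,m_n\le n^{9w}\,g^{-t/4}\,m_n.\tag{7}$$

**Step 6: conclusion.** Use (5) if $t\le h/(12\log n)$, and (7) otherwise. In both cases
$$|\mathcal M_t|\le n^{9w}\,2^{-h\log g/(48\log n)}\,m_n.$$
Summing over $t$ completes the proof. ∎

## 5. Proofs of Theorem 1 and Corollary 3

**First application.** For matroids in $\mathcal G$ we may take $g=\lceil\frac12\log n\rceil$. By (1), we may take $h=k/n$. For $k\ge n^{5/2}$,
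$$\log(kn^{9w})=O\Bigl(\frac k{n\log n}\Bigr),\qquad \frac{h\log g}{48\log n}=\Omega\Bigl(\frac{k\log\log n}{n\log n}\Bigr).$$
So the probability that $M\in\mathcal G$ and a given set $Y_0$ lies in a cluster of size $k$ is at most $2^{-k/(n\log n)}$. The set $Y_0$ determines $r$, and there are at most $4^n$ pairs $(Y_0,k)$.

Let $\mathcal T$ consist of the members of $\mathcal G$ whose clusters all have fewer than $n^{5/2}$ vertices. We have shown that
$$\Pr(M\notin\mathcal T)\le2^{-n^{4/3}}.\tag{8}$$

**Second application.** A cone of height three has $\Omega(n^3)$ vertices. So in a member of $\mathcal T$, every $(r-3)$-set is independent and every $(r+3)$-set spans. We may now take $g=\lfloor n/3\rfloor$. Moreover, every vertex of rank $r-1$ is shallow.

Let $K$ be a cluster with $k\ge n^{3/2}$ vertices in such a matroid. By Lemma 7, at least $k/2$ of its vertices are shallow. By Lemma 4, each of these has fewer than $3n$ neighbours in $K$.

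Choose $j=\lfloor k/(12n)\rfloor$ pairwise nonadjacent shallow vertices in succession. There are at least $k/4$ choices each time. So the number of stable subsets of $K$ is at least
$$\frac{(k/4)^j}{j!}\ge(3n)^j\ge n^{k/(24n)}.$$

Apply Proposition 8 with $h=k\log n/(24n)$. Since $\log g\ge\frac12\log n$, the resulting probability bound is at most $k\,n^{9w}\,n^{-k/(2304n)}$. Here $w=O(1+k/n^2)=o(k/n)$. Summing over $k<n^{5/2}$ shows that, for every $Y_0\subseteq E$ and every $k_0\ge n^{3/2}$,
$$\Pr\bigl(M\in\mathcal T\text{ and $Y_0$ lies in a cluster of size at least }k_0\bigr)\le n^{-k_0/(3000n)}.\tag{9}$$

**Proof of Theorem 1.** Take $k_0=n^2/10$ in (9), sum over $Y_0$, and use (8). With probability at least $1-n^{-cn}$, we have $M\in\mathcal T$ and every cluster has fewer than $n^2/10$ vertices.

A dependent $(r-2)$-set would give a cluster with at least $\binom{n-r+2}2$ vertices. A nonspanning $(r+2)$-set would give one with at least $\binom{r+2}2$ vertices. An $r$-set of rank at most $r-2$ would have all its $r(n-r)$ neighbours in its cluster. Each of these numbers exceeds $n^2/10$, so properties 1–3 hold.

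The non-bases of the truncation are the dependent $(r-1)$-sets of $M$. Suppose two of them shared $r-2$ elements. Their intersection would be independent and would span both. Their union would then be an $r$-set of rank $r-2$, contrary to property 3. So the truncation is sparse paving. ∎

**Proof of Corollary 3.** Assume properties 1–3. Write $\rho$ for the rank function, and put $\mu=\min(r,n-r)$ and $\lambda(X)=\rho(X)+\rho(E\setminus X)-r$.

Suppose that $X$ is the smaller side of a $j$-separation, so $\lambda(X)<j\le|X|\le n/2$. If $|X|\le\mu-2$, then $X$ is independent and its complement spans, giving $\lambda(X)=|X|$. Hence $|X|\ge\mu-1$. Property 3 implies $\rho(Z)\ge\min(|Z|,r)-1$ for every $Z$. Therefore
$$\lambda(X)\ge\min(|X|,\mu)-2\ge\mu-3,$$
and $j\ge\mu-2$. The estimate $\mu=n/2-O(\sqrt n)$ is from [12].

Every non-basis contains at least $r-1$ independent $(r-1)$-sets. Each independent $(r-1)$-set spans a hyperplane with at most $r+1$ elements, so it lies in at most two non-bases. The number of non-bases is thus at most
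$$\frac2{r-1}\binom n{r-1}=\frac{4+o(1)}n\binom nr.$$
The lower bound of the same order is from [13]. ∎

## 6. Proof of Theorem 2

We use one more result of Pendavingh and van der Pol.

**Theorem B** ([14, Lemma 3.5]). *There is $\varepsilon>0$ such that, for large $n$ and every $r$, a permutation of $E$ moving at least three elements leaves at most $s_n^{1-\varepsilon}$ stable sets of $J$ invariant.*

A matroid is determined by $(r,U(M))$ and the stable set $W(M)$, and $W(M)$ is invariant under all automorphisms. By Lemma 6(iii), at most $n!\,2^{o(N/n)}s_n^{1-\varepsilon}$ members of $\mathcal G$ have an automorphism moving at least three elements. Since $\log s_n\ge N/n$,
$$\Pr(\text{some automorphism moves at least three elements})\le2^{1-n^2}.\tag{10}$$

It remains to exclude transpositions. For sparse paving matroids, this was done in [14] by inserting a circuit-hyperplane. Our control of clusters allows a similar insertion in general.

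Call a cluster *small* if it has fewer than $n^{3/2}$ vertices, and *large* otherwise. Let $\mathcal T'$ consist of the members of $\mathcal T$ that satisfy properties 1–3 and have at most $2^n/n^{10}$ vertices in large clusters. By Theorem 1, (8), (9) and Markov's inequality, almost all matroids belong to $\mathcal T'$. Write $\Gamma(Y)$ for the set consisting of $Y$ and its neighbours, so $|\Gamma(Y)|\le n^2$.

**Small clusters have short descriptions.** In a member of $\mathcal T'$, each non-basis lies in at most two full cliques, by Lemma 4(c). A small cluster is therefore a single vertex or a union of at most $5\sqrt n$ full cliques. By Lemma 4(a), these cliques can be listed so that the first contains any prescribed vertex of the cluster and each later one meets an earlier one. There are $n^{O(1)}$ choices at each stage. Hence, for a given $Y$, only $2^{o(n)}$ vertex sets can occur as a small cluster meeting $\Gamma(Y)$.

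**There are many places to insert.** Fix distinct $e,f\in E$, and let $M\in\mathcal T'$ have the transposition $(e\,f)$ as an automorphism. Let $V$ be the set of vertices containing $e$ but not $f$. By Lemma 6(i), $|V|\ge2^n/(5n)$. No circuit-hyperplane lies in $V$, because its image under $(e\,f)$ would be an adjacent non-basis.

We claim that, for at least $2^n/n^4$ vertices $Y\in V$, the set $\Gamma(Y)$ meets at most two clusters. If $V$ contains at least $2^n/n^4$ non-bases, these vertices will do, since for each of them $\Gamma(Y)$ meets just one cluster.

Otherwise, for all but at most $2^n/n^2$ vertices $Y\in V$, the set $\Gamma(Y)\cap V$ contains no non-basis. The rest of $\Gamma(Y)$ lies in the two cliques $\langle Y-e\rangle$ and $\langle Y+f\rangle$, each of which meets at most one cluster. This proves the claim.

The set $\Gamma(Y)$ meets a large cluster for at most $2^n/n^8$ vertices $Y$. So there are at least $2^n/n^5$ vertices $Y\in V$ for which $\Gamma(Y)$ meets at most two clusters, all of them small.

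**The insertion.** For each such $Y$, declare the vertices of those clusters to be bases, and then declare $Y$ a non-basis. Lemma 5 shows that the result is a matroid $M'$. Its only circuit-hyperplane in $V$ is $Y$. So $M'$ determines $Y$, and leaves $2^{o(n)}$ possibilities for $M$.

It follows that at most $2^{-n+o(n)}m_n$ members of $\mathcal T'$ have $(e\,f)$ as an automorphism. Summing over $e$ and $f$ gives
$$\Pr(\text{some transposition is an automorphism})=o(1).\tag{11}$$

**Conclusion.** Equations (10) and (11) prove the labelled asymmetry conjecture. A permutation group in which no member moves three or more elements has order at most two. By the orbit–stabiliser theorem,
$$1\le\frac{n!\,f_n}{m_n}=\mathbb E\,|\operatorname{Aut}(M)|\le1+o(1)+n!\,2^{1-n^2}=1+o(1).$$

Finally, let $\mathcal F$ be an isomorphism-closed class with $\Pr(M\in\mathcal F)=o(1)$. The proportion of isomorphism classes that lie in $\mathcal F$ is
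$$\frac1{n!\,f_n}\sum_{M\in\mathcal F}|\operatorname{Aut}(M)|\le\Pr(M\in\mathcal F)+\mathbb E\bigl(|\operatorname{Aut}(M)|-1\bigr)=o(1).$$
This proves the transfer to unlabelled matroids, including the unlabelled asymmetry conjecture. ∎

## 7. The remaining step

Proposition 8 uses only one operation: replacing a cluster by a stable subset. We show that a large class closed under this operation can have a positive proportion of non-paving members. The example is built on Knuth's Hamming-code construction [8].

Let $E=\mathbb F_2^\ell\setminus\{0\}$ with $\ell\ge4$, and put $r=2^{\ell-1}$. Fix $v\in E$, and let $S$ be the stable set of $r$-sets with sum $v$. All nonzero sums are equally frequent, and the $r$-sets with sum zero form a stable set. Hence $|S|=(1+o(1))N/n$.

There are $r$ linear hyperplanes $\Pi$ that avoid $v$. For each, put $X=\Pi\setminus\{0\}$. Then $|X|=r-1$ and $X$ has sum zero. The clique $\langle X\rangle$ has $r$ vertices. A vertex outside this clique but adjacent to it has the form $(X\setminus\{x\})\cup\{y,z\}$ with $y,z\notin\Pi$. Its sum lies in $\Pi$, so it is not in $S$. The $r$ cliques are also pairwise disjoint and nonadjacent.

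Consider all rank-$r$ matroids whose non-bases lie in the union of $S$ and these cliques. This class has $2^{(1+o(1))N/n}$ members and is closed under our operation. By Lemma 4(a), each of the cliques contains no non-basis, contains exactly one, or is full. That gives $r+2$ possible states.

All combinations of states occur. Any selection of full cliques defines the dual of a paving matroid, because the sets $E\setminus X$ pairwise share $r/2\le n-r-2$ elements. Isolated non-bases can then be added by Lemma 5(b).

A member of the class is paving exactly when none of these cliques is full. The proportion of paving members is therefore
$$\Bigl(1-\frac1{r+2}\Bigr)^r\longrightarrow\frac1e .$$
So a proof of the full paving conjecture must go beyond replacing clusters by stable subsets.
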